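\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title[Finite mapping class group orbits in rank at most $2g-2$]{Representations of surface groups with finite mapping class group orbit and rank at most $2g-2$}
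\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be an orientable surface of genus $g\ge 18$ with any number of punctures, and let $\rho:\pi_1(\Sigma)\to \GL_r(\C)$ be a representation whose isomorphism class has finite orbit under the mapping class group. We prove that if $r\le 2g-2$, then $\rho$ has finite image. This bound is best possible. It improves the bound $r<\sqrt{g+1}$ of Landesman and Litt, which in turn strengthened a theorem of Lawrence and Litt. For unitary $\rho$, we reach the same conclusion in a range of ranks exponential in $g$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
This paper determines, for $g\ge18$, the least rank of a representation of a genus $g$ surface group with infinite image and finite mapping class group orbit.

Let $\Sigma$ be an orientable surface of genus $g$ with $n\ge0$ punctures; boundary components may be treated as punctures. As in \cite{LaL}, a complex representation of $\pi_1(\Sigma)$ is \emph{MCG-finite} if its isomorphism class has finite orbit under $\MCG(\Sigma)$.

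\begin{thm}\label{main}
Suppose $g\ge18$, and let
\[\rho:\pi_1(\Sigma)\to\GL_r(\C)\]
be MCG-finite. If $r\le 2g-2$, then $\rho$ has finite image.
\end{thm}

The proof is completed in Section \ref{main-pf}.

\begin{remark}
The bound is sharp. For all $g\ge2$ and $n\geq 0$, Example \ref{sharp} gives an MCG-finite representation of rank $2g-1$ with infinite image.
\end{remark}

\begin{remark}
Lawrence and Litt \cite[Theorem 1.1.1]{LaL} proved that $\rho$ has finite image if its pullback to every finite cover is MCG-finite. Landesman and Litt \cite[Theorem 1.2.1]{LL} showed that no covers are needed when $r<\sqrt{g+1}$, answering a question of Whang. They also gave an example of rank $2g+1$ with infinite image. To our knowledge theirs is the best previous bound. See \cite{BGMW,CH} for rank two, and \cite{Kas} for representations fixed by the whole pure mapping class group.
\end{remark}

In the setting of \cite{LaL}, a single cover of genus linear in $r$ therefore suffices.

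\begin{cor}
Let $\rho$ be a rank $r$ representation of $\pi_1(\Sigma)$, where $\chi(\Sigma)<0$. If the pullback of $\rho$ to one connected finite cover of genus at least $\max(18,r/2+1)$ is MCG-finite, then $\rho$ has finite image.
\end{cor}

The semisimple case of Theorem \ref{main} comes from two statements which do not require $g\ge18$.

\begin{thm}\label{exp}
Let $\rho$ be semisimple and MCG-finite of rank $r$. Suppose that $\rho$ sends every nonseparating simple closed curve to an element of finite order, or that $\rho$ is unitary. If
\[2(g+5)\,r^2\le 2^g,\]
then $\rho$ has finite image.
\end{thm}

\begin{thm}\label{unip}
Suppose $g\ge2$, and let $\rho$ be irreducible and MCG-finite of rank $r$. If $\rho$ sends some nonseparating simple closed curve to an element of infinite order, then $r\ge 2g-1$.
\end{thm}

\begin{remark}\label{fifteen}
We have $2(g+5)(2g-2)^2\le2^g$ for $g\ge15$. So these two theorems give Theorem \ref{main} for semisimple $\rho$ as soon as $g\ge15$. The quantum representations of \cite{KS} show that the range in Theorem \ref{exp} cannot be better than exponential; see \cite[Example 10.2.4]{LL}.
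\end{remark}

\subsection{The algebro-geometric setting}
Consider a family of smooth $n$-punctured curves of genus $g$ whose base dominates $\M_{g,n}$. A local system on the total space restricts to an MCG-finite representation on each fiber \cite[\S1.3]{LL}. Thus, for $g\ge18$, every such local system of rank at most $2g-2$ has finite monodromy on the fibers.

Our treatment of non-semisimple representations bears on the Putman--Wieland conjecture. Proposition \ref{irred} shows that, for $g\ge18$, the higher Prym representation attached to an irreducible representation $U$ of a finite group stays irreducible on all finite-index subgroups when $\dim U\le(g-1)^2$. In particular it has no nonzero finite orbits. The latter statement was proved for $\dim U<g$ in \cite[Theorem 1.4.2]{LL}.

\subsection{Plan of the proof of Theorem \ref{main}}
We start from the observation in \cite{LaL} that an intertwining operator for a mapping class commutes with all loops outside its support.

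For Theorem \ref{exp}, we find a subsurface on which $\rho$ is still irreducible, and whose complement $S$ has genus two. Roughly speaking, each loop added to a subsurface halves the dimension of the centralizer, on average. This is a relative form of Scott's inequality \cite{Sco}. The homomorphism $\rho$ itself, and not just its conjugacy class, then has finite orbit under $\MCG(S)$. This forces $\rho(\pi_1S)$ to be finite, by an analogue of \cite[Theorem 1.1]{BKMS} for surfaces with boundary. To prove that analogue we combine the Shafarevich morphism with a variant of Keel's argument \cite[\S3]{Keel} that the relative dualizing sheaf is not semiample.

For Theorem \ref{unip}, we cut along a curve with infinite monodromy and induct on the genus. Extensions are handled by Proposition \ref{irred} together with a theorem of Landesman, Litt and Sawin \cite{LLS}. There we use random subproducts, a device from computational group theory \cite{BCFLS}.

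\subsection{Questions}
Our counting arguments fail in small genus, and we leave that case open.

\begin{question}
Does Theorem \ref{main} hold for $3\le g\le17$?
\end{question}

\begin{question}
Can the bound in Theorem \ref{unip} be made exponential in $g$?
\end{question}

\section{MCG-finiteness}

\subsection{Definitions}
Fix $x\in\Sigma$ and write $\pi=\pi_1(\Sigma,x)$. Mapping classes fix each puncture, and fix the boundary pointwise. The group $\MCG(\Sigma,x)$ of classes fixing $x$ contains $\pi$ as the point-pushing subgroup, and acts on it by conjugation. Subsurfaces are connected. For a representation $U$ of $\pi$ and a subsurface $H\ni x$, we write $U^H$ for the invariants of $\pi_1(H,x)$.

If $U$ is MCG-finite, then $\E\dim U^H$ denotes the average of $\dim U^H$ over the orbit of $U$. It depends only on the $\MCG(\Sigma)$-orbit of $H$.

A \emph{standard system} is a list of simple loops
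\[a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n\]
generating $\pi$ and meeting only at $x$, where $c_j$ bounds a disc around the $j$th puncture. We require the following order around $x$. First come, for $i=1,\dots,g$, the start of $a_i$, the start of $b_i$, the end of $a_i$ and the end of $b_i$. Then come the start and end of each $c_j$. We call $(a_i,b_i)$ the $i$th \emph{handle}. The subsurface \emph{spanned} by some loops is a regular neighborhood of their union.

A \emph{subproduct} of a list is the product of a sublist, taken in order. Every subproduct of a standard system is represented by a simple loop, which is nonseparating exactly when it involves some $a_i$ or $b_i$. The elements $a_i^{-1}b_i$ and $a_ib_i^{-1}$ are also nonseparating simple loops.

\subsection{Results from non-abelian Hodge theory}
For a nilpotent endomorphism $N$, let $M(N)$ be its monodromy filtration, centered at $0$. ``Harmonic metric'' will mean tame, purely imaginary, pluriharmonic metric.

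\begin{thm}[Mochizuki]\label{moc}
Let $\LL$ be a local system on a smooth quasi-projective variety $X$.
\begin{enumerate}
\item[(a)] $\LL$ is semisimple if and only if it has a harmonic metric. Harmonic metrics pull back to harmonic metrics. If $\LL=\bigoplus\LL_i\otimes E_i$ is the isotypic decomposition and $h_i$ is harmonic on $\LL_i$, then the harmonic metrics on $\LL$ are the $\bigoplus h_i\otimes g_i$ with $g_i$ constant.
\end{enumerate}
Now let $\LL$ be semisimple, with unipotent monodromy along a simple normal crossings divisor $\bigcup D_i$ in a partial compactification of $X$. At a point of this divisor, let $N_i$ be the logarithms of the local monodromies, and put $N_I=\sum_{i\in I}N_i$.
\begin{enumerate}
\item[(b)] The local system $\Gr^{M(N_i)}\LL$ on the open stratum of $D_i$ is semisimple.
\item[(c)] For $J\subset I$, the filtration $M(N_I)$ induces on $\Gr_k^{M(N_J)}$ the monodromy filtration of $N_I$, centered at $k$.
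\end{enumerate}
\end{thm}

Part (a) is in \cite[Chapter 25]{Mo2}, and extends work of Corlette and Jost--Zuo. Part (b) is the nearby cycles part of Kashiwara's conjecture, proved in \cite{Mo2} and also in \cite{Dri,Gai}. Part (c) is the compatibility of weight filtrations proved in \cite{Mo1}; it extends a theorem of Cattani and Kaplan.

Next, let $D=\bigcup D_i$ be a simple normal crossings divisor on a smooth projective surface $Y$. A \emph{filtered local system} is a local system on $Y\setminus D$ together with a finite decreasing filtration $F_i$, by sub-local systems, on a punctured tubular neighborhood of each $D_i$. Put $\langle F,F'\rangle=\sum_{a,b} ab\dim\Gr_F^a\Gr_{F'}^b$, and
\[c_1=\sum_{i,a}a\rk\Gr^a_{F_i}\,[D_i],\qquad
\ch_2=\frac12\sum_i\langle F_i,F_i\rangle D_i^2+\sum_{i<j}\ \sum_{p\in D_i\cap D_j}\langle F_i,F_j\rangle_p.\]
Stability for a divisor class $A$ is defined by the slope $c_1\cdot A/\rk$. It is tested on sub-local systems with the induced filtrations.

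\begin{thm}[{\cite[Theorem 1.6 and Proposition 1.7]{Mo3}}]\label{BG}
A filtered local system which is stable for an ample class satisfies $\ch_2\le c_1^2/(2\rk)$.
\end{thm}

Finally, we need the Shafarevich morphism.

\begin{thm}[{\cite[Theorem 1.3]{BBT}}]\label{shaf}
Let $\LL$ be a semisimple local system on a connected normal variety $X$. There is a morphism $f$ from $X$ to a projective space with the following property. For every morphism $j:T\to X$ from a connected normal variety, $f\circ j$ is constant if and only if $j^*\LL$ has finite monodromy.
\end{thm}

\subsection{Basic properties of MCG-finiteness}\label{basic}
Restrictions to subsurfaces and irreducible constituents of MCG-finite representations are MCG-finite; see \cite[\S2.2]{LaL}. If $g\ge1$, an MCG-finite character has finite order. Indeed, Dehn twisting shows that its value on each nonseparating simple loop is a root of unity, and these loops generate $\pi$.

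For the rest of this subsection, let $g\ge3$ and let $\rho:\pi\to\GL(V)$ be irreducible and MCG-finite. Let $\Gamma\subset\MCG(\Sigma,x)$ be the stabilizer of its isomorphism class. By Schur's lemma, the intertwining operators define a homomorphism
\[\tilde\rho:\Gamma\to\operatorname{PGL}(V)\]
extending the projectivization of $\rho$. Thus $\Gamma$ acts on $U=\mathfrak{sl}(V)$, preserving the trace form.

The preimage of $\tilde\rho(\Gamma)$ in $\operatorname{SL}(V)$ is finitely generated, so it has a neat subgroup of finite index. Hence we may choose a torsion-free finite-index normal subgroup $\Gamma_0$ of $\MCG(\Sigma,x)$, contained in $\Gamma$, on which $\tilde\rho$ lifts to $\operatorname{SL}(V)$ with neat image. The lift is a semisimple local system $\VV$ on the corresponding cover $X$ of $\M_{g,n+1}$.

Let $\overline X$ be the normalization of $\Mbar_{g,n+1}$ in $X$, and let $X^+\subset\overline X$ be the Zariski open set over which $\VV$ extends. The local fundamental group at a boundary point is commensurable with the group of Dehn twists about the pinched curves. So the point lies in $X^+$ if $\tilde\rho$ kills a power of each of these twists.

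Dehn twists act quasi-unipotently in all linear representations of $\MCG(\Sigma,x)$; see \cite[Proposition 2.1]{KLS}, which goes back to Bridson and Aramayona--Souto. We apply this to the representation induced from $\Gamma_0$. For each simple closed curve $a\subset\Sigma\setminus\{x\}$ we obtain a nilpotent $N_a\in\mathfrak{sl}(V)$ with
\[\tilde\rho(T_a^m)=\exp(mN_a)\]
for all sufficiently divisible $m$. It commutes with $\rho(\pi_1(\Sigma\setminus a,x))$.

\begin{lem}\label{twist}
Let $a,a'$ be nonseparating curves bounding an annulus which contains $x$ and has core $\alpha\in\pi$. Let $w\in\pi$ be a suitably oriented simple loop crossing the annulus once. Then $\rho(\alpha)$ is quasi-unipotent, and for sufficiently divisible $m$,
\[N_{a'}-N_a=\pm\tfrac1m\log\rho(\alpha^m),\qquad N_{a'}=\rho(w)N_a\rho(w)^{-1}.\]
Moreover, $N_a=0$ if and only if $\rho(\alpha)$ has finite order.
\end{lem}

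\begin{proof}
We have $T_{a'}T_a^{-1}=\alpha^{\pm1}$, and pushing $x$ around $w$ carries $a$ to $a'$. Since $\det\rho$ has finite order, the first assertions follow. Thus $\rho(\alpha)$ has finite order exactly when $N_a$ commutes with $\rho(w)$. In that case $N_a$ commutes with all of $\rho(\pi)$, and so vanishes.
\end{proof}

\begin{lem}\label{restrict}
Let $H$ be a subsurface whose boundary curves are nonseparating and have finite order under $\rho$. Then $\rho|_{\pi_1H}$ is semisimple.

Let $K$ be a second such subsurface, meeting $H$ in exactly one boundary curve, and suppose that $x$ lies on this curve. Then the trace form is nondegenerate on $U^H+U^K$.
\end{lem}

\begin{proof}
Choose a harmonic metric on the local system defined by $U$ on a $\Gamma/\Gamma_0$-equivariant resolution of $X^+$. By Theorem \ref{moc}(a), we may average it to make it $\Gamma$-equivariant. It is constant along the fibers of the resolution, since the local system is trivial there. So it descends to a continuous metric over $X^+$.

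Both claims are immediate when $H$ is an unpunctured annulus, and the second is immediate when $K$ is. Otherwise, pinch the boundary curves, so that $H$ and $K$ become components of a stable curve. Let $x$ move in this curve, avoiding the punctures. By Lemma \ref{twist} we stay in $X^+$, even when $x$ reaches a node.

The metric therefore restricts to a harmonic metric for $U$ on a Zariski open subset of $H$. (One checks this on a finite cover of $H$ which lifts to the resolution.) So $U$, and hence $V$, is semisimple under $\pi_1H$. Moreover, $U^H$ is orthogonal for the metric to its unique invariant complement, and that complement is the orthogonal of $U^H$ for the trace form. The same holds for $K$.

By continuity, both orthogonality statements hold for the metric at the common node. There the orthogonal of $U^H+U^K$ for the trace form equals its orthogonal for a positive definite Hermitian form. This proves nondegeneracy.
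\end{proof}

\section{Proof of Theorems \ref{main}, \ref{exp} and \ref{unip}}

\subsection{Some useful lemmas}
We begin with a variant of Keel's argument. Let $C$ be a smooth projective curve of genus at least $2$ with $\End(\operatorname{Jac}C)=\Z$. Give $C\times C^N$ the coordinates $(y,p_1,\dots,p_N)$, and put
\[\sigma_i=\{y=p_i\}\cong C^N,\qquad \Delta_{ij}=\{p_i=p_j\}\subset C^N,\qquad \Delta_i=\bigcup_{j\ne i}\Delta_{ij}.\]

\begin{lem}\label{keel}
Let $N\ge3$, and let $Z\subset C\times C^N$ be an effective divisor containing no $\sigma_i$. If $Z\cap\sigma_i\subset\Delta_i$ for $i=1,2,3$, then $Z$ has degree zero on the fibers of $C\times C^N\to C^N$.
\end{lem}

\begin{proof}
We first show that each point of $C^N\setminus\Delta_i$ lies on a complete curve $T\subset C^N\setminus\Delta_i$ on which $p_i$ is nonconstant. For two factors, pull back a hypersurface section of $\operatorname{Jac}C$ missing the origin under the difference map. This gives a curve through any chosen point off the diagonal. It misses the diagonal, so it is finite over both factors. In general, take a component of a fiber product of such curves over $C$.

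The group $\Pic(C^N)$ is the direct sum of the $p_i^*\Pic(C)$ and the $\Z\Delta_{ij}$, and similarly for $C\times C^N$. Write
\[Z\sim y^*A+B+\sum_j k_j\sigma_j,\qquad A\in\Pic(C),\quad B\in\Pic(C^N).\]
Then
\[Z|_{\sigma_i}\sim p_i^*(A-k_i\omega_C)+B+\sum_{j\ne i}k_j\Delta_{ij}.\]
For $i=1,2,3$ this is a combination of the $\Delta_{ij}$, so $B\in p_i^*\Pic(C)+\sum_j\Z\Delta_{ij}$. As this holds for three values of $i$, we get $B=0$. It follows that $A=k\omega_C$ with $k=k_1=k_2=k_3$.

For any $i$, intersect the effective divisor $Z|_{\sigma_i}$ with a curve $T$ through a general point. This gives $k_i\le k$. The fiber degree of $Z$ is therefore at most $k(\deg\omega_C+N)$, and it suffices to show that $k=0$.

Let $T$ be the normalization of one of our curves for $i=1$. On $C\times T$, the divisor $Z-\sum k_j\sigma_j$ is that of a meromorphic section of $y^*\omega_C^{\otimes k}$. Near $\sigma_1$ this divisor equals $-k\sigma_1$. In a local coordinate $z$ on $C$, put $\epsilon=z(y)-z(p_1)$. The section then has the form
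\[u\cdot(1+\alpha_z\epsilon+\cdots)\,(dz/\epsilon)^k,\]
where $u$ and $\alpha_z$ are local holomorphic functions on $T$, and $u$ is nowhere zero. For another coordinate $w=w(z)$, one computes
\[\alpha_z=w'\alpha_w+\frac k2\cdot\frac{w''}{w'},\]
with derivatives evaluated at $p_1$. Averaging over the fibers of $p_1:T\to C$ gives local holomorphic functions on $C$ obeying the same rule. If $k\ne0$, they define a holomorphic connection on $\omega_C$. This is impossible, since $\deg\omega_C\ne0$.
\end{proof}

\begin{prop}\label{framed}
Let $S\subset\Sigma$ be a subsurface of genus at least $2$ with at least three boundary components. Suppose that its complement is connected and contains $x$. Let $\varphi:\pi\to G$ be a homomorphism whose orbit in $\Hom(\pi,G)$ under $\MCG(S)$ is finite. If the group $\varphi(\pi_1S)$ has a faithful semisimple complex representation, then it is finite.
\end{prop}

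\begin{proof}
Let $\Lambda\subset\MCG(S)$ be a finite-index normal subgroup fixing $\varphi$, and choose $y\in S$. Moving $y$ into a collar of the $i$th boundary component gives a splitting $s_i$ of
\[1\to\pi_1(S,y)\to\MCG(S,y)\to\MCG(S)\to1.\]
Join $y$ to $x$ through the first boundary component. Extend $\varphi$ to $\pi_1(S,y)\rtimes s_1(\Lambda)$ by making it trivial on $s_1(\Lambda)$.

This extension is trivial on every $s_i(\Lambda)$. Indeed, $s_i(\lambda)$ and $s_1(\lambda)$ differ by the loop $\lambda(\delta)\delta^{-1}$ or its inverse, where $\delta$ is an arc in $S$ from the first boundary component to the $i$th. Close up $\delta$ through the complement of $S$ to a loop $\ell$. The difference becomes $\lambda(\ell)\ell^{-1}$, which $\varphi$ kills.

Now restrict to the preimage of a torsion-free finite-index subgroup of $\varphi(\pi_1S)$. On this preimage, $\varphi$ kills every element conjugate into some $s_i(\MCG(S))$. It also kills every product of boundary twists, because the $j$th boundary twist is central and lies in $s_i(\MCG(S))$ for $i\ne j$. So $\varphi$ descends to a finite-index subgroup of $\pi_1(\M_{h,N+1})$. Here $h$ is the genus of $S$, and $N$ counts its boundary components and punctures, with boundary components listed first.

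Take $C$ as above, of genus $h$, and restrict to the configuration space in $C\times C^N$. We obtain a connected finite \'etale cover $X'$ of this space, with a semisimple local system $\LL$. Along the fibers over $C^N$, the monodromy of $\LL$ has finite index in $\varphi(\pi_1S)$. Let $X''$ be the Zariski open set, in the normalization of $C\times C^N$ in $X'$, over which $\LL$ extends.

For $i\le3$, consider the neighborhood of $\sigma_i\setminus\Delta_i$ on which $y$ is much closer to $p_i$ than any other $p_j$ is. A loop of configurations in it preserves the curve enclosing $y$ and $p_i$, and so comes from a conjugate of $s_i(\MCG(S))$. Thus $\LL$ is trivial over this neighborhood. In particular, the preimage of $\sigma_i\setminus\Delta_i$ lies in $X''$, and the morphism $f$ of Theorem \ref{shaf} maps it to a finite set.

Suppose $\varphi(\pi_1S)$ is infinite. Then $f$ is nonconstant on the components of the fibers of $X'\to C^N$. Pull back to $X'$ a general hyperplane, which misses the finite sets just found. Let $Z\subset C\times C^N$ be the image of its closure. Then $Z$ satisfies the hypotheses of Lemma \ref{keel} and has positive fiber degree, a contradiction.
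\end{proof}

The next two lemmas produce subsurfaces without invariants.

\begin{lem}\label{lantern}
Let $\rho$ and $U=\mathfrak{sl}(V)$ be as in Section \ref{basic}, and suppose that all nonseparating simple closed curves have finite order under $\rho$. Let $K\subset\Sigma$ be a sphere with four holes (boundary curves or punctures), meeting a subsurface $H$ in exactly one boundary curve $\gamma$. Assume that all boundary curves of $H$ and $K$ are nonseparating, except that $H$ may be a disc. Let $P_1,P_2,P_3\subset K$ be pairs of pants joining $\gamma$ to the three other holes. Then
\[\sum_{i=1}^3\E\dim U^{H\cup P_i}\le\E\dim U^H+2\,\E\dim U^{H\cup K}.\]
\end{lem}

\begin{proof}
Place $x$ on $\gamma$, and put $U'=(U^K)^\perp$ and $W=(U^H+U^K)\cap U'$. By Lemma \ref{restrict}, $U'$ has no trivial $\pi_1K$-constituent, and the trace form $q$ is nondegenerate on $U'$ and on $W$. (If $H$ is a disc, apply that lemma to $H\cup K$; then $W=U'$.) For a pair of pants $P\subset K$ containing $\gamma$, we have
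\[W\cong U^H/U^{H\cup K},\qquad W\cap U^P\cong U^{H\cup P}/U^{H\cup K}.\]

Lift the free group $\pi_1(\M_{0,4})$ to $\MCG(K)$. Let $\Lambda$ be its subgroup of elements lying in $\Gamma$, of index $d$, and let $B\to\Mbar_{0,4}$ be the associated branched cover. Let $Y$ be the minimal resolution of $B\times_{\Mbar_{0,4}}\Mbar_{0,5}$. The preimage $Y^\circ\subset Y$ of $\M_{0,5}$ has fundamental group $\pi_1K\rtimes\Lambda$. This group acts on $U'$ through $\tilde\rho$, and on $W$ through its quotient $\Lambda$. We obtain a local system $\LL=U'\oplus W$ on $Y^\circ$, with invariant form $q\oplus(-q)$.

Let $\sigma\subset Y$ be the section corresponding to $\gamma$. Each cusp $s$ of $B$ has a ramification index $e_s$, and determines a pair of pants $P_s\supset\gamma$ up to $\Lambda$. Pull back the corresponding $(-1)$-curve of $\Mbar_{0,5}$, and let $D_s$ be the part lying over $s$. Then
\[\sigma^2=-d,\qquad \sigma\cdot D_s=e_s,\qquad D_s^2=-e_s.\]

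Put $W_s=W\cap U^{P_s}$. Let $L_s\subset L\subset U'\oplus W$ be the diagonal copies of $W_s\subset W$; they are isotropic. The subspace $L$ is invariant under $\gamma$ and $\Lambda$, and hence under the monodromy near $\sigma$. The subspace $L_s$ is invariant under $\pi_1P_s$ and the stabilizer of the cusp, and hence under the monodromy near $D_s$.

Along $\sigma$, filter $\LL$ by $L\subset L^\perp\subset\LL$, with weights $1,0,-1$. Along a component of $D_s$ of multiplicity $m$, filter it by $L_s\subset L_s^\perp\subset\LL$, with weights $m,0,-m$. Give it weight $0$ along all other boundary components. Then $c_1(\LL)=0$, and
\[\ch_2(\LL)=\sigma^2\dim W+\sum_s(2\sigma\cdot D_s+D_s^2)\dim W_s=-d\dim W+\sum_se_s\dim W_s.\]

We claim that $\ch_2(\LL)\le0$. Let $F$ be the class of a fiber of $Y\to B$. The two summands of $\LL$ have no common constituent on a fiber. So every sub-local system has the form $\LL_1=U_1\oplus W_1$, and
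\[c_1(\LL_1)\cdot F=\dim(\LL_1\cap L)-\rk(\LL_1\to\LL/L^\perp).\]
The first term is at most $\dim W_1$. The second is at least $\dim W_1$, since $q$ is nondegenerate on $W$. Thus $\LL$ is $F$-semistable.

Its Jordan--H\"older factors are $F$-stable with $c_1\cdot F=0$. Their subobjects have only finitely many Chern classes, so they remain stable for ample classes close to $F$. By Theorem \ref{BG} and the Hodge index theorem, each factor has $\ch_2\le0$. Finally, $\ch_2(\LL)$ is at most the sum of $\ch_2$ over the factors. Indeed, the self-intersection terms are additive, and passing to the associated graded can only increase the dimensions of the intersections $F_i^a\cap F_j^b$. This proves the claim.

Now $\frac1d\sum_se_s\dim W_s$ is the average of $\sum_i\dim(W\cap U^{P_i})$ over the $\pi_1(\M_{0,4})$-orbit of $\rho$. We have shown that it is at most $\dim W$. Averaging over the whole mapping class group orbit gives the lemma.
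\end{proof}

For representations with finite image there is an elementary argument, which gives a better rate.

\begin{lem}\label{subprod}
Let $U$ be a representation of $\pi$ with finite image and $U^\pi=0$. Let $H$ be an unpunctured subsurface of genus $h\le g-1$ with one boundary component. Then
\[\E\dim U^H\le\tfrac{12}{11}\,4^{-h}\dim U.\]
\end{lem}

\begin{proof}
Fix an invariant Hermitian metric. For any subspace $W\subset U$ and any $v,\gamma\in\pi$, we claim that
\begin{equation}\label{three}
\dim W^v+\dim W^\gamma+\dim W^{v\gamma}\le\dim W+2\dim W^{v,\gamma},
\end{equation}
where superscripts denote fixed vectors. Suppose that $u_1\in W^v$, $u_2\in W^\gamma$ and $u_1+u_2\in W^{v\gamma}$. Then $(\gamma-1)u_1=(v^{-1}-1)u_2$. The right side is orthogonal to $u_1$, so $\gamma u_1=u_1$, and hence $vu_2=u_2$. Thus the kernel of $W^v\oplus W^\gamma\oplus W^{v\gamma}\to W$ has dimension $2\dim W^{v,\gamma}$. This proves \eqref{three}.

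Next, suppose that no nonzero vector of $W$ is fixed by all of $\gamma_0,\dots,\gamma_N$. Let $u$ be $\gamma_0$ times a uniformly random subproduct of $\gamma_1,\dots,\gamma_N$. Then the mean of $\dim W^u$ is at most $\frac12\dim W$. This is clear for $N=0$. For the inductive step, write $u=v$ or $u=v\gamma_N$, apply \eqref{three} with $\gamma=\gamma_N$, and use the inductive hypothesis for the subspace $W^{\gamma_N}$.

Now let $H_j$ be spanned by the first $j\le g-2$ handles of a standard system. Let $a$ be a random subproduct of the remaining generators. Condition on $a$ being nonseparating, an event of probability $1-4^{j-g}$. Extend the first $j$ handles to a new standard system with $a_{j+1}=a$, and let $b$ be $b_{j+1}$ times a random subproduct of the later generators. Then $H_j$, $a$ and $b$ span a subsurface of the same type as $H_{j+1}$. Applying the previous paragraph twice gives
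\[\E\dim U^{H_{j+1}}\le\tfrac14\,(1-4^{j-g})^{-1}\,\E\dim U^{H_j}.\]
The lemma follows, since $\prod_{t\ge2}(1-4^{-t})\ge\frac{11}{12}$.
\end{proof}

\subsection{Proof of Theorem \ref{exp}}
We may assume that $\rho$ is irreducible of rank $r\ge2$, so that $g\ge7$. If $\rho$ is unitary, then nonseparating simple curves have finite order by Lemma \ref{twist}. So Lemma \ref{lantern} applies under either hypothesis. Put $D=\dim U=r^2-1$.

Say that a subsurface has \emph{type $(k,j)$} if it has genus zero, has $k+1$ boundary components, has connected complement, and contains exactly the first $j$ punctures. Here $0\le k\le g$. Let $w(k,j)=\E\dim U^H$ for $H$ of this type, and put
\[\delta_k=w(k,0)-w(k+1,0),\qquad \varepsilon_k=w(k,0)-w(k,n).\]

Apply Lemma \ref{lantern} with $H$ of type $(k,0)$ and $H\cup K$ of type $(k+2,0)$. This gives $2\delta_{k+1}\le\delta_k$ for $0\le k\le g-2$. Apply it again with $H$ of type $(k,j)$ and $H\cup K$ of type $(k+1,j+1)$, where $1\le k\le g-1$. This gives
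\[2w(k+1,j)+w(k,j+1)\le w(k,j)+2w(k+1,j+1).\]
Summing over $j$, we find $2\varepsilon_{k+1}\le\varepsilon_k$. Since $\sum_k\delta_k\le D$ and $\varepsilon_1\le D$, we conclude that
\[2\delta_{g-1}\le\delta_{g-2}\le\frac{D}{2^{g-1}-1},\qquad \varepsilon_g\le\frac{D}{2^{g-1}}.\]

We also have $w(g,0)\le\varepsilon_g+g\delta_{g-1}$. To see this, consider the vectors fixed by $a_1,\dots,a_g$, which span a subsurface of type $(g,0)$. Invariance under all the $c_j$ imposes $\varepsilon_g$ conditions on average. Invariance under $b_i$ imposes $\delta_{g-1}$ conditions on average on the larger space fixed by the $a_l$ with $l\ne i$. Together these conditions cut out $U^\pi=0$. Therefore
\[w(g-2,0)=\delta_{g-2}+\delta_{g-1}+w(g,0)\le\frac{(g+5)D}{2^g-2}<\frac12.\]

Cut $\Sigma$ into subsurfaces $H_+$ and $H_-$ of types $(g,n)$ and $(g,0)$. Choose $K_\pm\subset H_\pm$ of type $(g-2,0)$. After replacing $\rho$ by another member of its orbit, we may assume that $U$ has no invariants on $K_+$ and none on $K_-$.

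Place $x$ in $K_\pm$, and let $S$ be the complement of $K_\pm$. It has genus $2$ and $g-1$ boundary components. An intertwining operator for an element of $\Gamma\cap\MCG(S)$ commutes with $\rho(\pi_1K_\pm)$, so it is scalar. Hence the homomorphism $\rho$ has finite orbit under $\MCG(S)$. By Lemma \ref{restrict} and Proposition \ref{framed}, $\rho(\pi_1S)$ is finite. As $S\supset H_\mp$, both $\rho(\pi_1H_+)$ and $\rho(\pi_1H_-)$ are finite.

We finish with a standard argument (compare \cite{LR}). Let $\overline X\to\overline B$ be the Stein factorization of $\overline X\to\Mbar_{g,n}$. Let $F_0$ be its fiber over a point obtained by pinching $\partial H_+$. The pinched curves and the loops around the punctures have finite order, so $F_0\subset X^+$. The monodromy of $\VV$ is finite on the normalization of each component of $F_0$. So the morphism $f$ of Theorem \ref{shaf} maps $F_0$ to a finite set, and hence into an affine open set. By properness, a general fiber also lies in $X^+$ and maps into this affine set. It is therefore contracted, which means that $\tilde\rho(\Gamma_0\cap\pi)$ is finite. Since $\det\rho$ has finite order, $\rho$ has finite image. \qed

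\subsection{Proof of Theorem \ref{unip}}
We induct on $g$. In genus $2$, a semisimple MCG-finite representation into $\operatorname{SL}_2(\C)$ has finite image \cite[Theorem A]{BGMW}. After twisting by a character of finite order, this gives $r\ge3$.

Now let $g\ge3$. By Lemma \ref{twist} there is a nonseparating curve $a$ with $N_a\ne0$. For any such curve, the isomorphisms $\Gr_k^{M(N_a)}\cong\Gr_{-k}^{M(N_a)}$ show that
\begin{equation}\label{repeat}
V|_{\pi_1(\Sigma\setminus a)}\text{ has a repeated irreducible constituent.}
\end{equation}

\smallskip
\noindent\emph{Case 1: there are disjoint curves $a,b$ with connected complement, such that $N_a\ne0$ and $N_b\ne0$.}

Apply Theorem \ref{moc}(b) along the boundary divisor of $\overline X$ where $a$ is pinched. It shows that $\Gr^{M(N_a)}V$ is semisimple under the stabilizer of $a$ in $\Gamma_0$. This stabilizer contains $\Gamma_0\cap\pi_1(\Sigma\setminus a)$ as a normal subgroup, so $\Gr^{M(N_a)}V$ is also semisimple under $\pi_1(\Sigma\setminus a)$.

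If $b$ has infinite order on $\Gr^{M(N_a)}V$, it therefore has infinite order on some constituent $\tau$. By induction $\dim\tau\ge2g-3$, and \eqref{repeat} gives $r\ge\dim\tau+2\ge2g-1$. The same applies with $a$ and $b$ exchanged. So suppose that $b$ has finite order on $\Gr^{M(N_a)}V$, and that $a$ has finite order on $\Gr^{M(N_b)}V$. We will reach a contradiction.

Choose $b'$ and $w$ for the curve $b$ as in Lemma \ref{twist}, both disjoint from $a$. Then $N_b=N_{b'}$ on $\Gr^{M(N_a)}V$. We apply Theorem \ref{moc}(c) at a point where $a,b,b'$ are pinched, working on a ramified cover of an \'etale chart of $\Mbar_{g,n+1}$. The three filtrations
\[M(N_a+N_b),\qquad M(N_a+N_{b'}),\qquad M(N_a+N_b+N_{b'})\]
induce the same filtration on $\Gr^{M(N_a)}V$. So they have the same value of
\[\|M\|=\sum_k k^2\dim\Gr^M_kV.\]
On the other hand, for $J\subset I$, the filtration induced by $M(N_I)$ on $\Gr_k^{M(N_J)}$ is symmetric about $k$. Hence $\|M(N_I)\|\ge\|M(N_J)\|$, with equality only if $M(N_I)=M(N_J)$. The three filtrations are therefore equal, and they are nontrivial.

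Now $\rho(w)$ carries the first filtration to the second. So $M(N_a+N_b)$ is preserved by $w$ as well as by $\pi_1(\Sigma\setminus(a\cup b))$, and thus by $\pi_1(\Sigma\setminus a)$. By symmetry it is preserved by $\pi_1(\Sigma\setminus b)$. These two groups generate $\pi$, contradicting irreducibility.

\smallskip
\noindent\emph{Case 2: $N_a\ne0$, and $N_b=0$ for every nonseparating curve $b$ of $\Sigma'=\Sigma\setminus a$.}

We first show that $V|_{\pi_1\Sigma'}$ is not semisimple. If it were, its centralizer would be reductive, and would contain an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e=N_a$. By Lemma \ref{twist}, $N_{a'}-N_a$ is nonzero and commutes with $f$, while $N_{a'}$ is conjugate to $e$. But the Slodowy slice $e+\ker(\operatorname{ad}f)$ meets the conjugacy class of $e$ only at $e$.

So $V|_{\pi_1\Sigma'}$ has a nonsplit subquotient
\[0\to\tau_1\to E\to\tau_2\to0\]
with $\tau_1,\tau_2$ irreducible. The group $\pi_1\Sigma'$ acts on the affine space of linear sections $\tau_2\to E$, with no fixed point. For a subsurface $H\ni x$, let $A(H)$ be the fixed set of $\pi_1H$.

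Call $H\subset\Sigma'$ \emph{admissible} if it is compact, has connected complement in $\Sigma'$, and is either a disc or has at least two boundary components. Lemma \ref{restrict} then shows that $V|_{\pi_1H}$ is semisimple. So $A(H)$ is nonempty, and is an affine space under $\Hom_{\pi_1H}(\tau_2,\tau_1)$.

Suppose $H$ is admissible and $\pi_1H$ has rank at most $2g-4$. We claim that we can attach a band to $H$ so that it stays admissible and $A(H)$ shrinks. Let $S$ be the complement of $H$ in $\Sigma'$.
\begin{itemize}
\item If $H$ is a disc, the claim holds because nonseparating simple loops generate $\pi_1\Sigma'$.
\item Suppose $H$ has at least three boundary components. We may use any simple arc in $S$ joining two different ones. Together with $\pi_1H$, these arcs generate $\pi_1\Sigma'$.
\item Suppose $H$ has two boundary components. Then $S$ has positive genus. We may use any nonseparating simple arc from the first component to itself, and these arcs generate $\pi_1S$. If none of them shrinks $A(H)$, then $\pi_1S$ fixes $A(H)$ pointwise. Attach one of them, and then a disjoint arc from the first component to the second. The resulting subsurface $H'$ is admissible. A point of $A(H')$ is fixed by $\pi_1H$, by $\pi_1S$ and by the second arc, and hence by $\pi_1\Sigma'$. This is absurd.
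\end{itemize}

Starting from a disc, we obtain admissible subsurfaces $H_0\subset\dots\subset H_{2g-3}$ along which $\dim\Hom_{\pi_1H_k}(\tau_2,\tau_1)$ strictly decreases. Decompose $\tau_1$ and $\tau_2$ into irreducible summands under $\pi_1H_k$. Let $G_k$ be the bipartite graph on these summands which joins a summand of $\tau_1$ to a summand of $\tau_2$ when they are isomorphic. It has $\dim\Hom_{\pi_1H_k}(\tau_2,\tau_1)$ edges. Let $\Phi_k$ be its number of vertices minus its number of components.

Choosing one $\pi_1H_k$-constituent of each irreducible representation of $\pi_1H_{k+1}$ embeds $G_{k+1}$ in $G_k$. The graph $G_k$ has an extra edge. Since the components of $G_{k+1}$ are complete bipartite, this edge does not join two vertices of one such component. Hence $\Phi_k>\Phi_{k+1}$, and
\[\dim\tau_1+\dim\tau_2-1=\Phi_0\ge2g-3+\Phi_{2g-3}.\]
If $\tau_1\cong\tau_2$, then $\Phi_{2g-3}\ge1$. If not, then $r>\dim\tau_1+\dim\tau_2$ by \eqref{repeat}. Either way, $r\ge2g-1$. \qed

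\subsection{Extensions}
Let $U$ now be an irreducible representation of $\pi$ with finite image, of dimension $d$. Let $\Gamma\subset\MCG(\Sigma,x)$ be any finite-index subgroup fixing the homomorphism $\pi\to\GL(U)$. It acts on $H^1(\pi,U)$. Let
\[\HH\subset H^1(\pi,U)\]
be the subspace of classes which vanish on the loops around the punctures. It has dimension at least $(2g-2)d$, and carries a nondegenerate invariant Hermitian intersection form.

\begin{lem}\label{local}
Let $K\ni x$ be an unpunctured subsurface with at least three boundary components, whose complement $S$ is connected of genus at least $2$. Suppose $U^K=0$. Then a class in $H^1(\pi,U)$ has finite orbit under $\Gamma\cap\MCG(S)$ if and only if it vanishes on $S$. Consequently, every self-adjoint $\Gamma$-equivariant endomorphism of $\HH$ preserves $\ker(\HH\to H^1(K,U))$.
\end{lem}

\begin{proof}
A class vanishing on $S$ is supported in $K$, so it is fixed. Conversely, suppose that $\phi\in\Gamma\cap\MCG(S)$ fixes the class of a cocycle $c$. Then $\phi^*c-c$ is a coboundary vanishing on $\pi_1K$, so it is zero. Thus, if $[c]$ has finite orbit, so does the associated homomorphism $\pi\to U\rtimes\GL(U)$. The image of $\pi_1S$ is finitely generated and virtually abelian, so it has a faithful semisimple representation. By Proposition \ref{framed} it is finite, and so $[c]$ vanishes on $S$.

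An equivariant endomorphism therefore preserves the space of classes supported in $K$. By Poincar\'e duality, the orthogonal of this space is $\ker(\HH\to H^1(K,U))$.
\end{proof}

\begin{prop}\label{irred}
Suppose $g\ge18$ and $d\le(g-1)^2$. Then every nonzero $\Gamma$-invariant subspace $W\subset H^1(\pi,U)$ contains $\HH$.
\end{prop}

\begin{proof}
If $U$ is trivial, some class in $W$ is nonzero on a nonseparating curve. Twisting about that curve shows that $W\cap\HH\ne0$. We conclude because $\Gamma$ has Zariski dense image in $\operatorname{Sp}_{2g}$. So assume that $U$ is nontrivial.

\smallskip
\noindent\emph{Step 1: choosing generators.}
Put $h=\lfloor g/2\rfloor-4$ and $t=g-h-3$. Given a standard system, let $H$ be spanned by its first $h+3$ handles, and call the other $t$ handles \emph{outer}. For each pair of consecutive outer handles, fix an unpunctured subsurface of genus $t-2$ with one boundary component, disjoint from $H$ and from that pair. For the last pair, take a parallel copy of the span of the other outer handles; it is also disjoint from the $c_j$. We ask that:
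\begin{enumerate}
\item[(i)] $U$ has no invariants on the span of the first $h$ handles;
\item[(ii)] $U$ has no invariants on any of the $t-1$ subsurfaces just fixed;
\item[(iii)] $U$ is irreducible on the span of the outer handles.
\end{enumerate}
Apply Lemma \ref{subprod} to $U$ and to $\mathfrak{sl}(U)$. The proportion of the orbit of $U$ for which one of these conditions fails is at most
\[\tfrac{12}{11}\left(4^{-h}d+(t-1)4^{2-t}d+4^{-t}d^2\right).\]
For $d=(g-1)^2$, this is less than $0.44$ when $g=18$ and less than $0.39$ when $g=19$. Each term decreases when $g$ increases by $2$. So, after replacing $U$ by a member of its orbit, we may assume (i)--(iii) for any two given standard systems. As $2(h+3)<g$, we may choose these so that their subsurfaces $H$ can be isotoped apart.

For either system, let $H_0$ be spanned by the first $h$ handles and by $a_{h+1},a_{h+2},a_{h+3}$. It has four boundary components, and $U^{H_0}=0$. The group $\Gamma$ acts on $H^1(\pi,U)/\HH$ through a finite group, as it permutes the punctures of the cover trivializing $U$. If $W\cap\HH=0$, then every class in $W$ has finite orbit. By Lemma \ref{local} it vanishes outside $H_0$, so it lies in $\HH$. This is absurd. It therefore suffices to prove that $\HH$ is irreducible.

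\smallskip
\noindent\emph{Step 2: projectors are scalar on a large subspace.}
The representation $\HH$ underlies a polarized complex variation of Hodge structure on a finite cover of $\M_{g,n+1}$. If it is reducible, then by \cite[Proposition 1.13]{Del} it is the orthogonal direct sum of two nonzero invariant subspaces. Let $P$ be the projector onto one of them.

A class vanishing on $H_0$ has a unique representative cocycle $c$ vanishing on $\pi_1H_0$. The class vanishes on the span of $H_0$ and a loop $w$ exactly when $c(w)=0$. Apply Lemma \ref{local} to these spans for $w=b_{h+1},b_{h+2},b_{h+3}$. We find that $P$ preserves
\[Z=\ker(\HH\to H^1(H,U)),\]
which we regard as a space of cocycles vanishing on $\pi_1H$. In the same way, $P$ preserves $\{c\in Z:c(w)=0\}$ for every nonseparating simple loop $w$ outside $H$. (Here we isotope $H$ so that $x\in\partial H$.)

Consider the following pairs $(v,w)$, formed from outer handles:
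\[(a_i,b_i),\quad(a_i^{-1},b_i),\quad(a_i,b_i^{-1}),\quad(b_i,a_{i+1}),\quad(a_{g-1},b_gc_j).\]
In each case $v$, $w$ and $vw$ are nonseparating simple loops outside $H$. Moreover, the map
\[Z\to U\oplus U,\qquad c\mapsto(c(v),c(w)),\]
is surjective. Indeed, let $K$ be the span of $H$, $v$ and $w$, so that $\pi_1K$ is the free product of $\pi_1H$ and the free group on $v,w$. The obstruction to extending a class on $K$ to an element of $\HH$ lies in $H^2_c(\Sigma\setminus K,U)$. This is the space of coinvariants of $U$ on the connected surface $\Sigma\setminus K$, and it vanishes by (ii).

For each of the loops $u=v,w,vw$, there is thus an endomorphism $P_u$ of $U$ with $(Pc)(u)=P_u\,c(u)$. The identities $c(vw)=c(v)+vc(w)$ and $c(u^{-1})=-u^{-1}c(u)$ give
\[P_v=P_{vw}=vP_wv^{-1},\qquad P_{u^{-1}}=u^{-1}P_uu.\]
The first three pairs show that $P_{a_i}=P_{b_i}$, and that this endomorphism commutes with $a_i$ and $b_i$. The fourth shows that it is independent of $i$. By (iii) it is a scalar $\lambda$, and the fifth pair gives $P_{b_gc_j}=\lambda$. A cocycle in $Z$ is determined by its values on these loops, so $P$ acts on $Z$ by $\lambda$.

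\smallskip
\noindent\emph{Step 3: comparing the two systems.}
By Step 2, one of the two summands of $\HH$ contains $Z$, so the other lies in $Z^\perp$. The space $Z^\perp$ consists of the classes supported in $H$, and
\[\dim Z^\perp\le\dim H^1(H,U)=(2h+5)d\le(g-3)d.\]
Our two standard systems give two such spaces. They are orthogonal, because their supports are disjoint. If the same summand lies in both, it is isotropic, and hence zero. If different summands lie in them, then $\dim\HH\le(2g-6)d$. Both alternatives are impossible, so $\HH$ is irreducible.
\end{proof}

For small $d$, the monodromy group is known exactly.

\begin{thm}[{\cite[Theorem 1.9]{LLS}}]\label{big}
If $g>\max(2d+1,d^2)$, then the Zariski closure of the image of $\Gamma$ in $\GL(\HH)$ has identity component $\operatorname{SL}(\HH)$, $\operatorname{Sp}(\HH)$ or $\operatorname{SO}(\HH)$.
\end{thm}

\subsection{Proof of the main theorem}\label{main-pf}
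\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the space of $\rho$. By Theorems \ref{unip} and \ref{exp} and Remark \ref{fifteen}, every irreducible constituent of $V$ has finite image. It remains to show that $V$ is semisimple.

Suppose it is not. Let $V_1$ be the socle of $V$, and let $V_2$ be the socle of $V/V_1$. The resulting class in $\operatorname{Ext}^1(V_2,V_1)$ is nonzero. We can therefore choose isotypic components $\sigma_i\otimes M_i\subset V_i$, and an irreducible summand $U\subset\Hom(\sigma_2,\sigma_1)$, for which the corresponding component
\[e\in H^1(\pi,U)\otimes\Hom(M_2,M_1)\]
is nonzero. Put $d_i=\dim\sigma_i$, $m_i=\dim M_i$ and $d=\dim U$. Since $m_1d_1+m_2d_2\le2g-2$, we have
\begin{equation}\label{amgm}
d\,m_1m_2\le(m_1d_1)(m_2d_2)\le(g-1)^2.
\end{equation}

Let $\Gamma\subset\MCG(\Sigma,x)$ be a finite-index subgroup fixing both the homomorphism $\rho^{\mathrm{ss}}$ and the isomorphism class of $\rho$. The socle filtration is canonical. So each $\phi\in\Gamma$ moves $e$ to a translate of $e$ under $\GL(M_1)\times\GL(M_2)$. In particular, the image $W$ of
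\[e:\Hom(M_2,M_1)^\vee\to H^1(\pi,U)\]
is $\Gamma$-invariant. By \eqref{amgm} and Proposition \ref{irred}, $W$ contains $\HH$. Hence $m_1m_2\ge(2g-2)d$, and \eqref{amgm} gives $d^2\le(g-1)/2$. So Theorem \ref{big} applies. Let $\mathfrak s$ be the simple Lie algebra of the group it provides.

Consider the algebraic subgroup of $\GL(M_1)\times\GL(M_2)$ preserving $\ker e$. It acts on $W$, and its image in $\GL(W)$ contains that of $\Gamma$. Thus $\mathfrak s$ is a subquotient of $\mathfrak{gl}(M_1)\oplus\mathfrak{gl}(M_2)$. By Levi's theorem it embeds in one of the two factors. Since $\dim\HH\ge34$, the smallest nontrivial representation of $\mathfrak s$ has dimension $\dim\HH$. So some $m_i$ is at least $2g-2$. Then $r\ge m_1+m_2\ge2g-1$, contrary to hypothesis.
\end{proof}

\subsection{An example: an MCG-finite representation of rank $2g-1$}
The following is a twisted form of the rank $2g+1$ example in \cite{LL}.

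\begin{ex}\label{sharp}
Let $g\ge2$, and let $\overline\Sigma$ be the closed surface obtained by filling in the punctures. Choose a nontrivial character $\chi:\pi_1(\overline\Sigma)\to\{\pm1\}$. Then $H^1(\overline\Sigma,\chi)$ has dimension $2g-2$. Choose cocycles representing a basis, and assemble them into a cocycle $c$ with values in $\C^{2g-2}$. Put
\[\rho(\gamma)=\begin{pmatrix}\chi(\gamma)I_{2g-2}&c(\gamma)\\0&1\end{pmatrix}\in\GL_{2g-1}(\C).\]
Changing the basis or the representatives conjugates $\rho$. So the isomorphism class of $\rho$ depends only on $\chi$, and it is fixed by the finite-index stabilizer of $\chi$. The representation is not semisimple, so its image is infinite. Its pullback to $\pi_1(\Sigma)$ has the same properties.
\end{ex}

\end{document}
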